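\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand\CC{\mathcal C}
\newcommand\CO{\mathcal O}
\newcommand\BF{\mathbf F}
\newcommand\BQ{\mathbf Q}
\newcommand\BZ{\mathbf Z}
\newcommand\fa{\mathfrak a}
\newcommand\fb{\mathfrak b}
\newcommand\fd{\mathfrak d}
\newcommand\fl{\mathfrak l}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\Nrd{Nrd}
\DeclareMathOperator\Res{Res}

\begin{document}

\title{Kernels of polarizations of abelian varieties over arbitrary fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a reciprocity law, with values in ideal class groups of real cyclotomic fields, that is obeyed by the kernel of every polarization of every abelian variety over a nonarchimedean local field. We deduce that over every number field there are two-dimensional mod-$\ell$ Galois representations with cyclotomic determinant that are not kernels of polarizations in any dimension. On the other hand, for odd $\ell$, every absolutely irreducible symplectic mod-$\ell$ representation of a number field is a composition factor of the kernel of every polarization in some isogeny class.

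We also determine, for every isogeny class over every field, the kernels of the polarizations that are not pulled back from polarizations of smaller degree. This gives a necessary and sufficient condition for the class to contain a principally polarized variety, and replaces a theorem withdrawn by Howe.
\end{abstract}

\maketitle

\section{Introduction}

Which finite group schemes over a field $k$ are kernels of polarizations? One can ask this while letting the abelian variety range over all varieties over $k$, or while confining it to one isogeny class. In this paper we find a new obstruction for the first problem, and we solve the second for the polarizations from which all others are pulled back.

Call a finite commutative group scheme $G$ \emph{symplectic} if it is equipped with a nondegenerate alternating pairing $G\times G\to\mathbf G_m$. The kernel of a polarization is symplectic \cite[\S23]{Mumford}. So is any representation of the absolute Galois group $\Gamma_k$ in $\GL_2(\BF_\ell)$ with cyclotomic determinant. If the dimension of the variety is unrestricted, one might expect there to be no further condition. This is not so.

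\begin{theorem}\label{Tmain}
Let $k$ be a number field. For every prime $\ell$ in a set of positive density, there is an absolutely irreducible representation $\Gamma_k\to\GL_2(\BF_\ell)$ with cyclotomic determinant that is not the kernel of a polarization of any abelian variety over~$k$.
\end{theorem}

The reason is a reciprocity law, Theorem~\ref{Tlaw}. It uses the action of inertia at one place of $k$ to tie together the primary parts of a kernel at different primes.

For the second problem, call a polarization \emph{minimal} if it is not the pullback of a polarization by an isogeny of degree greater than~$1$. Theorem~\ref{Tlocalglobal} determines the kernels of the minimal polarizations in an arbitrary isogeny class, in terms of a condition at each prime and an explicit global condition for each simple factor. In particular it decides whether the class contains a principally polarized variety. For powers the answer is especially simple.

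\begin{theorem}\label{Tpowers}
Let $X$ be an abelian variety over any field. There is a number $d\in\{1,2,4\}$ such that, for $n\ge3$, the variety $X^n$ is isogenous to a principally polarized variety if and only if $d$ divides~$n$. There is an abelian surface over $\BQ$ with $d=4$.
\end{theorem}

Finally, although the representations of Theorem~\ref{Tmain} are never kernels, they can be forced to appear inside kernels.

\begin{theorem}\label{Tforced}
Let $k$ be a number field, let $p$ be an odd prime, and let $M$ be a symplectic group scheme over $k$ that is an absolutely simple $\BF_p[\Gamma_k]$-module. Then there is an isogeny class over $k$ in which $M$ is a composition factor of the kernel of every polarization.
\end{theorem}

We prove the reciprocity law and Theorem~\ref{Tmain} in Part~\ref{Plaw}. In Part~\ref{Pclass} we study a fixed isogeny class and prove Theorems~\ref{Tpowers} and~\ref{Tforced}. We do not obtain a full list of the group schemes that are kernels over a given number field. Proposition~\ref{Psharp} gives a family for which our law is the only obstruction.

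Howe studied the second problem over finite fields in \cite{HoweFinite}. In \cite{Howe} he proved Theorem~\ref{Tforced} when $M$ is the $p$-torsion of an elliptic curve, following related constructions of Silverberg and Zarhin \cite{SZ}. Theorem~3.2 of \cite{Howe} proposed a solution of the second problem over every field, but a corrigendum of 2022 withdrew it. Proposition~\ref{Pexample} gives an explicit counterexample to its statement. We repair it by replacing Grothendieck groups with Witt groups. The tools for this are classical: see \cite{QSS} for Witt groups of abelian categories, \cite{BT} for their use in finding self-dual invariant lattices, \cite{BK} for polarizations of least degree, and \cite{Orr} for hermitian forms attached to polarizations. Calegari \cite{Calegari} and Chidambaram \cite{Chidambaram} found symplectic representations that are not the full $\ell$-torsion of an abelian variety. In their problem the representation fixes the dimension of the variety, whereas in Theorem~\ref{Tmain} the dimension is arbitrary.

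\medskip\noindent
\textbf{Conventions and notation.}
Morphisms and polarizations are defined over the base field. We write $\widehat X$ for the dual of an abelian variety and $\widehat G$ for the Cartier dual of a finite group scheme. We set $f^*\lambda=\widehat f\lambda f$ and $\End^0X=(\End X)\otimes\BQ$, and $\dagger$ denotes a Rosati involution. The \emph{order ideal} of a finite module over a Dedekind domain is the product of the annihilators of its composition factors.

\section{Symplectic group schemes that are not kernels}\label{Plaw}

\subsection{Statement of the reciprocity law}

Let $k$ be a nonarchimedean local field with residue field $\BF_q$ of characteristic~$p$, and let $m>1$ be an odd divisor of $q+1$. Let $\zeta$ be a primitive $m$th root of unity and $\Phi_m$ its minimal polynomial. Put $L=\BQ(\zeta)$ and $F=\BQ(\zeta+\zeta^{-1})$, and let $\CO$ be the ring of integers of~$F$.

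The inertia group of $k$ is prosolvable, and its Hall subgroups for the primes dividing $m$ are procyclic. Let $\tau$ generate one of them. These subgroups are conjugate under inertia, so some lift $\varphi$ of the arithmetic Frobenius normalizes the chosen one. Then $\varphi\tau\varphi^{-1}=\tau^q$.

For a finite commutative group scheme $G$ over $k$, let $G^\flat$ be the kernel of $\Phi_m(\tau)$ on the geometric points of the prime-to-$mp$ part of~$G$. This is an exact functor of $G$, because $\tau$ acts on that part with order dividing a power of~$m$. We make $G^\flat$ a $\BZ[\zeta]$-module by letting $\zeta$ act as~$\tau$. Since $q\equiv-1\bmod m$, the element $\varphi$ acts conjugate-linearly, so the order ideal of $G^\flat$ is stable under complex conjugation. As $L/F$ is unramified outside $m$, this ideal equals $\fd(G)\BZ[\zeta]$ for a unique ideal $\fd(G)$ of~$\CO$.

The ideal $\fd(G)$ is multiplicative in exact sequences, so it depends only on the composition factors of~$G$. Cartier duality conjugates the order ideal, so $\fd(\widehat G)=\fd(G)$.

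Call a fractional ideal of $\CO$ \emph{negligible} if it lies in the group generated by the squares of ideals, the primes dividing $mp$, and the principal ideals with totally positive generators.

\begin{theorem}\label{Tlaw}
For every polarization $\lambda$ of every abelian variety over $k$, the ideal $\fd(\ker\lambda)$ is negligible.
\end{theorem}

\subsection{Proof of Theorem~\ref{Tlaw}}

By a \emph{special fiber} we will mean a polarized abelian variety $(B,\lambda)$ over $\overline\BF_q$, together with an action of $\BZ[\zeta]$ and an endomorphism $\pi$, such that
\[
\zeta^\dagger=\zeta^{-1},\qquad \pi^\dagger\pi=q,\qquad \pi\zeta=\zeta^{-1}\pi,
\]
and such that some power of $\pi$ is the Frobenius endomorphism of a model of $B$ over a finite field. We define $\fd$ for $\ker\lambda$, and for other finite subgroups stable under $\zeta$ and $\pi$, as above, with $\pi$ in place of~$\varphi$. If $f\colon B'\to B$ is an isogeny that commutes with $\zeta$ and $\pi$, then
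\begin{equation}\label{Eisogeny}
\fd(\ker f^*\lambda)=\fd(\ker\lambda)\,\fd(\ker f)^2,
\end{equation}
because $\ker\widehat f$ is dual to $\ker f$.

\begin{lemma}\label{Lreduce}
It is enough to prove that $\fd(\ker\lambda)$ is negligible for every special fiber.
\end{lemma}

\begin{proof}
Let $(A,\lambda)$ be a polarized abelian variety over $k$, and let $k'/k$ be a finite Galois extension over which $A$ is semistable. Let $B$ be the abelian quotient of the identity component of the geometric closed fiber of the N\'eron model over~$k'$.

We use the following standard facts (\cite{SGA}; \cite[Chapter~II]{FC}). For $\ell\ne p$ the module $T_\ell A$ has a functorial $\Gamma_k$-stable filtration with three torsion-free graded pieces, the middle one being $T_\ell B$. The Weil pairing puts the bottom piece for $A$ in perfect duality with the top piece for $\widehat A$, and vice versa. The polarization $\lambda$ induces a polarization $\lambda_B$ of~$B$.

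Since $\lambda$ is symmetric, the maps it induces on the top and bottom pieces are transposes of one another up to sign. So the $\ell$-part of $\ker\lambda$ has a filtration whose pieces are a module $N$, the $\ell$-part of $\ker\lambda_B$, and~$\widehat N$. The outer two pieces contribute a square to~$\fd$.

By functoriality of N\'eron models, $\Gamma_k$ acts semilinearly on $B$, preserving~$\lambda_B$. As in \cite[\S2]{ST}, the element $\tau$ therefore acts on all the $T_\ell B$ through one automorphism of $B$, of order dividing a power of $m$, and $\varphi$ acts through one endomorphism~$\pi$. The action on the Weil pairing shows that $\tau^\dagger\tau=1$ and $\pi^\dagger\pi=q$. A power of $\varphi$ lies in $\Gamma_{k'}$, so a power of $\pi$ is a Frobenius endomorphism.

The idempotent of $\BZ[1/m][\tau]$ that cuts out the kernel of $\Phi_m(\tau)$ is fixed by $\dagger$ and commutes with~$\pi$. Up to an isogeny whose degree divides a power of $m$, it splits off an orthogonal factor of~$B$. This factor is a special fiber, and its polarization has the same ideal $\fd$ as~$\lambda_B$.
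\end{proof}

\begin{lemma}\label{Lgeneric}
If $B$ is a special fiber on which $\pi^2+q$ is an isogeny, then $\fd(\ker\lambda)$ is negligible.
\end{lemma}

\begin{proof}
Let $u=-\pi^2/q$. Then $u$ commutes with $L$ and with $\pi$, we have $u^\dagger u=1$, and $1-u$ is invertible.

For $\ell\ne p$ the module $V_\ell B$ is free over $L\otimes\BQ_\ell$. The $\BQ_\ell$-traces of the elements $au^j$, for $a\in L$, are rational and independent of~$\ell$. Hence the characteristic polynomial $P$ of $u$ over $L\otimes\BQ_\ell$ lies in $L[x]$ and is independent of~$\ell$. It lies in $F[x]$, because $u$ commutes with the conjugate-linear map~$\pi$. Under each real embedding of $F$ the roots of $P$ have absolute value $1$, by the positivity of $\dagger$, and none of them equals~$1$. Therefore
\[
c=P(1)=\det(1-u)
\]
is a totally positive element of~$F$.

Now fix a prime $\ell\nmid mp$. Put $R=\BZ[\zeta]\otimes\BZ_\ell$ and $T=T_\ell B$, a free $R$-module. Let $\psi\colon T\times T\to\BZ_\ell$ be the alternating form given by $\lambda$, and let $T^\#$ be the dual lattice, so that $T^\#/T$ is the $\ell$-part of $\ker\lambda$. We have $\psi(\zeta x,\pi y)=\psi(x,\pi\zeta y)$, and $R$ is \'etale over~$\BZ_\ell$. So there is an $R$-\emph{bilinear} form $b$ on $T$ with
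\[
\psi(x,\pi y)=\operatorname{Tr}_{R/\BZ_\ell}b(x,y).
\]
Since $\pi T=T$, the order ideal of $T^\#/T$ is generated by $\det b$. Next,
\[
\psi(y,\pi x)=-\psi(\pi x,y)=-q^{-1}\psi(\pi^2x,\pi y)=\psi(ux,\pi y),
\]
so $b(y,x)=b(ux,y)$. Thus the form
\[
b((1-u)x,y)=b(x,y)-b(y,x)
\]
is alternating, and its determinant $c\det b$ is a square.

As $L/F$ is unramified above $\ell$, the ideal $c\,\fd(\ker\lambda)$ has even valuation at every prime of $F$ above~$\ell$. This holds for all $\ell\nmid mp$, and the lemma follows.
\end{proof}

\begin{lemma}\label{Lsupersingular}
If $B$ is a special fiber on which $\pi^2=-q$, then $\fd(\ker\lambda)$ is negligible.
\end{lemma}

\begin{proof}
We compare $B$ with one example. The group $\mu_m$ acts on the curve $y^2+y=x^m$ over $\overline\BF_q$, and each nontrivial character occurs once in its first cohomology. Let $B_0$ be the largest abelian subvariety of the Jacobian on which a chosen generator $\zeta$ satisfies $\Phi_m(\zeta)=0$, and let $\pi$ act as the $q$-power Frobenius. With the induced polarization $\lambda_0$ this is a special fiber. The degree of $\lambda_0$ divides a power of $m$, and $T_\ell B_0$ is free of rank $1$ over $\BZ[\zeta]\otimes\BZ_\ell$.

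On the rank-$2$ module $V_\ell B_0$ over $F\otimes\BQ_\ell$, the map $\pi$ has determinant~$q$. It has trace $0$, because it anticommutes with $\zeta-\zeta^{-1}$. So $\pi^2=-q$ on $B_0$ as well. The quaternion algebra $D=L\oplus L\pi$ over $F$ therefore acts up to isogeny on both $B$ and $B_0$, and
\[
D\otimes\BQ_\ell=\End_{F\otimes\BQ_\ell}V_\ell B_0.
\]

Over a large finite field, Frobenius acts on $B$ and $B_0$ as the same scalar. Tate's theorem \cite{Tate} then gives $\Hom(B_0,B)\otimes\BQ_\ell=\Hom(V_\ell B_0,V_\ell B)$. Passing to $D$-linear maps, we find that there is a $D$-linear isogeny $B_0^n\to B$ for some $n$, and that the commutant of $D$ in $\End^0B_0^n$ is $M_n(F)$.

By \eqref{Eisogeny} we may assume that $B=B_0^n$. The polarization $\lambda$ and the product polarization $\lambda_0^n$ induce the same involution on~$D$. Hence $\lambda=\lambda_0^n\circ S$ for a symmetric totally positive definite matrix $S\in M_n(F)$. After pulling back by an integer we may assume that $S\in M_n(\CO)$. Then, away from $mp$, the ideal $\fd(\ker\lambda)$ is generated by the totally positive element $\det S$.
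\end{proof}

To finish the proof of Theorem~\ref{Tlaw}, let $B$ be any special fiber. The endomorphism $\pi^2+q$ commutes with $\zeta$, with $\pi$, and with its own adjoint. By the positivity of $\dagger$, its image and the largest abelian subvariety of its kernel are orthogonal complements. Lemma~\ref{Lgeneric} applies to the first and Lemma~\ref{Lsupersingular} to the second. Equation~\eqref{Eisogeny} shows that $\fd(\ker\lambda)$ is negligible, and Lemma~\ref{Lreduce} completes the proof. \qed

\subsection{Proof of Theorem~\ref{Tmain}}

We first produce ideals that are not negligible, using dihedral fields of the kind studied by R\'edei.

\begin{lemma}\label{Lclass}
Given a finite set of primes, there are distinct odd primes $r$ and $s$ outside it with the following property. For $m=rs$, the field $F$ has a totally real quadratic extension $N$ that is Galois over $\BQ$, unramified over $F$, and split at all primes of $F$ dividing~$m$.
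\end{lemma}

\begin{proof}
Choose $r\equiv1\bmod16$, and let $b\in\BF_r^*$ have order $8$, so that $b$ is a square. Every ray class contains infinitely many primes of degree~$1$. So there is a totally positive integer $\beta$ of $\BQ(\sqrt r)$, with
\[
\beta\equiv1\bmod4\qquad\text{and}\qquad\beta\equiv b\bmod\sqrt r,
\]
whose norm is a prime $s$ outside the given set. Then $s\equiv1\bmod4$ and $s\equiv b^2\bmod r$, and $F$ contains $\sqrt r$ and~$\sqrt s$.

Put $N=F(\sqrt\beta)$. The conjugate of $\beta$ is $s/\beta$, so $N$ is Galois over $\BQ$ while $\BQ(\sqrt r,\sqrt\beta)$ is not. In particular $N\ne F$. The congruences show that $N/F$ is unramified outside $s$ and split above~$r$. Finally, $s$ has order $2$ in $\BF_r^*/\{\pm1\}$. So each completion of $F$ above $s$ contains the unramified quadratic extension of $\BQ_s$ as well as $\sqrt s$, and hence a square root of every element of~$\BQ_s$. The image of $\beta$ lies in $\BQ_s$, so $N/F$ is split above~$s$.
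\end{proof}

Let $k$ be a number field and $\tilde k$ its Galois closure. Choose a prime $t>3$ that is unramified in $k$ and congruent to $3$ modulo~$4$, and let $K=\BQ(\sqrt{-t})$. The class number $h$ of $K$ is odd and less than~$t$. Take $m$ and $N$ from Lemma~\ref{Lclass}, with $m$ prime to $th$ and to the discriminant of~$k$.

The Galois fields $\tilde k$, $K$ and $LN$ ramify at disjoint sets of primes, so they are linearly disjoint. Choose a prime $p$ that splits completely in $\tilde k$, is inert in $K$, and has complex conjugation as its Frobenius in~$LN$. Then $p\equiv-1\bmod m$, and $p$ splits completely in~$N$. Thus the Artin symbol of $N/F$ is trivial on all ideals that are negligible for the local field~$\BQ_p$.

Let $\ell$ be a prime that splits in $K$, splits completely in $L$ but not in $LN$, and satisfies $\gcd(\ell-1,h)=1$. Since $LN\neq L$ and $LN$ is linearly disjoint from $\BQ(\mu_{th})$, these primes have positive density.

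Choose a prime $\mathfrak q$ of $K$ above $\ell$, and a character $\theta\colon(\CO_K/p)^*\to\BF_\ell^*$ of order~$m$. Since $m$ is prime to $p-1$, the character $\theta$ is trivial on~$\BF_p^*$. Define a character of the unit id\`eles $\widehat\CO_K^*$, with values in $\BF_\ell^*$, by
\[
\chi(u)=(u\bmod\mathfrak q)\cdot\Bigl(\frac{u\bmod\sqrt{-t}}{t}\Bigr)\cdot\theta(u\bmod p).
\]
It is trivial on~$-1$. Class field theory identifies $\widehat\CO_K^*/\{\pm1\}$ with a subgroup of index $h$ in $\Gamma_K^{\mathrm{ab}}$. Here we normalize reciprocity so that $u\in\widehat\BZ^*$ raises roots of unity to the $u$th power. As $h$ is prime to $\ell-1$, the character $\chi$ extends to a character $\Gamma_K\to\BF_\ell^*$.

Let $G$ be the induced representation of~$\Gamma_\BQ$. Its determinant is the restriction of $\chi$ to $\widehat\BZ^*$ times the quadratic character of $K$, and this product is the cyclotomic character. At $p$, the element $\tau$ acts on $G$ with eigenvalues $z$ and $z^{-1}$ of order $m$, and $\varphi$ interchanges the eigenlines. So $G$ is absolutely irreducible over $\BQ_p$, and $\fd(G)$ is the prime
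\[
\fl=(\ell,\ \zeta+\zeta^{-1}-z-z^{-1})
\]
of~$F$. This prime is inert in $N$, so it is not negligible. By Theorem~\ref{Tlaw}, $G$ is not the kernel of a polarization over~$\BQ_p$. Since $k$ embeds in $\BQ_p$, the restriction of $G$ to $\Gamma_k$ has the required properties. \qed

\medskip

For the following family, the reciprocity law is sufficient as well as necessary.

\begin{proposition}\label{Psharp}
Let $m$ be an odd prime, and let $p\equiv-1\bmod m$ be an odd prime that splits completely in the narrow Hilbert class field of~$F$. Let $J$ be the Jacobian of $y^2=x^m+p$ over $F$, and let $\fa$ be an ideal of $\CO$ prime to~$mp$. Then $J[\fa]$ admits a symplectic pairing. It is the kernel of a polarization of some abelian variety over $F$ if and only if the narrow class of $\fa$ is a square.
\end{proposition}

\begin{proof}
Let $\lambda$ be the principal polarization of~$J$. For a totally positive $\alpha\in\CO$, the polarization $\lambda\alpha$ has kernel $J[\alpha]$, on which $\CO$ acts by self-adjoint maps. If $(\alpha)$ is $\fa$ times an ideal prime to $\fa$, then $J[\fa]$ is an orthogonal factor of $J[\alpha]$ and so is symplectic. If $(\alpha)=\fa\fb^2$ with $\fb$ integral, then $\lambda\alpha$ descends to $J/J[\fb]$, where its kernel is $J[\fa\fb]/J[\fb]\cong J[\fa]$.

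For the converse, embed $F$ in~$\BQ_p$. Over $\BQ_p(p^{1/2m})$ the curve becomes $y^2=x^m+1$, which has good reduction. So a suitable choice of $\tau$ acts on the prime-to-$p$ torsion of $J$ as the automorphism~$\zeta$. Then $\fd(J[\fa])=\fa$. The primes above $p$ have trivial narrow class, as does the prime $(2-\zeta-\zeta^{-1})$ above~$m$. Now apply Theorem~\ref{Tlaw}.
\end{proof}

\section{Minimal polarizations in an isogeny class}\label{Pclass}

In this part $k$ is an arbitrary field unless we say otherwise, and group schemes need not be reduced.

\subsection{Witt classes of polarizations}

A subgroup scheme $H$ of a symplectic group scheme $G$ is \emph{isotropic} if $H\subseteq H^\perp$. In that case $H^\perp/H$ is symplectic, and $G/H^\perp\cong\widehat H$. We call $G$ \emph{anisotropic} if it has no nonzero isotropic subgroup scheme over~$k$. An anisotropic $G$ is semisimple, since every subgroup scheme $H$ has $H^\perp$ as a complement.

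\begin{lemma}\label{Lwitt}
If $H$ is a maximal isotropic subgroup scheme of $G$, then $G_{\mathrm{an}}=H^\perp/H$ is anisotropic and is independent of $H$ up to isometry. Under the equivalence relation $G_{\mathrm{an}}\cong G'_{\mathrm{an}}$ and orthogonal sum, the symplectic group schemes over $k$ form an abelian group $W(k)$, which is killed by~$4$.
\end{lemma}

\begin{proof}
The quotient is anisotropic by maximality. If $H'$ is also maximal, then $H+(H'\cap H^\perp)$ is isotropic, so $H'\cap H^\perp\subseteq H$. Taking orthogonals gives $H^\perp\subseteq H'^\perp+H$. The same holds with $H$ and $H'$ exchanged. Hence both quotients are isometric to $(H^\perp\cap H'^\perp)/(H\cap H')$. It follows that orthogonal sum respects the equivalence relation.

An anisotropic $G$ is killed by a squarefree integer $n$, and there are integers $a,b$ with $a^2+b^2\equiv-1\bmod n$. The graph of $\left(\begin{smallmatrix}a&b\\-b&a\end{smallmatrix}\right)$ in $G^2\times G^2$ is its own orthogonal, so $G^4$ is equivalent to~$0$. (This last step is the idea of Zarhin's trick \cite{Zarhin}.)
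\end{proof}

For a polarization $\lambda$ of $X$, let $\partial(\lambda)$ be the class $[\ker\lambda]\in W(k)$, and let $\partial_\ell(\lambda)$ be the class of the $\ell$-primary part of $\ker\lambda$. By \cite[\S23]{Mumford}, $\lambda$ descends to $X/H$ exactly when $H$ is an isotropic subgroup scheme of $\ker\lambda$, and the kernel downstairs is then $H^\perp/H$. This has three consequences.
\begin{enumerate}
\item A polarization is minimal if and only if its kernel is anisotropic.
\item We have $\partial(f^*\lambda)=\partial(\lambda)$ for every isogeny~$f$. So $\partial$ extends to positive rational multiples of polarizations, by clearing denominators with squares.
\item An anisotropic $G$ is isometric to the kernel of a polarization of a variety isogenous to $X$ if and only if $[G]=\partial(\lambda)$ for some polarization $\lambda$ of~$X$.
\end{enumerate}

\begin{lemma}\label{Llocal}
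Let $\ell$ be any prime. If $\lambda$ and $\lambda'$ are polarizations of $X$ with $\lambda'=\beta^*\lambda$ for some $\beta\in(\End X\otimes\BQ_\ell)^*$, then $\partial_\ell(\lambda)=\partial_\ell(\lambda')$.
\end{lemma}

\begin{proof}
Multiplying $\lambda'$ by a square, we may assume that $\beta\in\End X\otimes\BZ_\ell$. Let $n>1$ be a power of $\ell$ that kills the $\ell$-part of $\ker\lambda'$. Choose an isogeny $f\in\End X$ congruent to $\beta$ modulo~$n^2$. Then $f^*\lambda$ and $\lambda'$ agree on $X[n^2]$, so their kernels have the same $\ell$-part. The two pairings on it agree as well, because they are given locally by $(x,y)\mapsto e_n(x,\lambda'z)$, where $nz=y$ and $e_n$ is the Weil pairing.
\end{proof}

\subsection{Statement of results}

Let $\CC$ be the isogeny class of $X=\prod X_i^{n_i}$, where the $X_i$ are simple and pairwise nonisogenous. Fix a polarization of each~$X_i$. Let $D_i=\End^0X_i$, let $K_i$ be its center, and let $K_i^+$ be the subfield of $K_i$ fixed by~$\dagger$. Recall \cite[\S21]{Mumford} that $D_i$ is a totally real field (type~I), a totally indefinite or totally definite quaternion algebra over such a field (types~II and~III), or a division algebra over a CM field (type~IV). The positive rational multiples of polarizations of $X$ correspond to tuples $h=(h_i)$, where $h_i$ is a positive definite hermitian form of rank $n_i$ over $(D_i,\dagger)$.

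A \emph{local family} consists of a nondegenerate hermitian form $h_{i,v}$ of rank $n_i$ over the completion $D_{i,v}$, for every $i$ and every finite place $v$ of~$K_i^+$. We require almost all of these forms to be unimodular with respect to a fixed order of~$D_i$. At each place there are only finitely many isometry classes of forms to choose from.

Given a local family and a prime $\ell$, weak approximation provides a positive definite $h$ that is isometric to the family at all places above~$\ell$. We call $\partial_\ell(h)$ the \emph{residue} of the family at~$\ell$. It is well defined by Lemma~\ref{Llocal}. If $\ell$ is invertible in $k$, it can be read from the Tate module: the family defines an alternating form on $V_\ell X$, and the residue is $[T^\#/T]$ for any Galois-stable lattice $T$ contained in its dual~$T^\#$.

A local family is \emph{coherent} if the appropriate condition below holds for each~$i$. We omit the index.

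\smallskip
\textbf{Type I:} There is a totally positive $a\in K$ with $\det h_v\in aK_v^{*2}$ for all $v$, and the product of the Hasse invariants of the $h_v$ is~$1$.

\textbf{Type II:} There is a totally positive $a\in K$ with $\Nrd h_v\in aK_v^{*2}$ for all~$v$.

\textbf{Type III:} There is no condition.

\textbf{Type IV:} The number of $v$ at which $\Nrd h_v$ is not a local norm from $K$ is even.

\begin{theorem}\label{Tlocalglobal}
A symplectic group scheme $G$ is isometric to the kernel of a minimal polarization of a variety in $\CC$ if and only if it is anisotropic and there is a coherent local family whose residue at each prime $\ell$ is the class of the $\ell$-part of~$G$. In particular, $\CC$ contains a principally polarized variety if and only if some coherent local family has all its residues equal to~$0$.
\end{theorem}

Unless a factor of type I or II has small multiplicity, the criterion becomes a single equation in a group, which is the form of answer sought in~\cite{Howe}. Let $R(\CC)\subseteq W(k)$ be the set of differences $\partial(\mu)-\partial(\nu)$, where $\mu$ and $\nu$ are polarizations of one and the same product $\prod X_i^{t_i}$ and the $t_i$ are arbitrary. Taking products shows that $R(\CC)$ is a subgroup. All polarizations in $\CC$ have the same image $I_\CC$ in $W(k)/R(\CC)$.

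\begin{theorem}\label{Tcoset}
Suppose that $n_i\ge3$ for every factor of type~\textup{I} and that $n_i\ge2$ for every factor of type~\textup{II}. Then an anisotropic $G$ is isometric to the kernel of a polarization of a variety in $\CC$ if and only if its image in $W(k)/R(\CC)$ is~$I_\CC$.
\end{theorem}

\subsection{Proofs of Theorems~\ref{Tlocalglobal} and~\ref{Tcoset}}

We use the classification of hermitian forms of a given rank at a finite place \cite[Chapter~10]{Scharlau}. In type~III there is one class. In type~IV the class is determined by the reduced norm modulo norms from~$K$. In type~II, if $D$ is ramified at $v$, the class is determined by the reduced norm modulo squares. If $D$ is split at $v$, forms of rank $n$ correspond to quadratic forms of dimension $2n$, and the reduced norm determines the discriminant.

\begin{proof}[Proof of Theorem~\ref{Tlocalglobal}]
By (1) and (3), it suffices to show that a local family is coherent if and only if it is isometric to the family of localizations of a positive definite form. Localizations are coherent by Hilbert reciprocity. For the converse we may treat one factor at a time.

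In type~I the claim is the existence theorem for quadratic forms with prescribed localizations \cite[72:1]{OMeara}. In type~III any positive definite form will do. In type~IV, class field theory gives a totally positive $a\in K^+$ with the prescribed local norm classes. Every totally positive element of $K^+$ is the reduced norm of a positive definite form of rank $n$, by \cite[Theorem~4.1]{HoweFinite}.

In type~II we have $x^\dagger=j\bar xj^{-1}$, where $j$ is a pure quaternion and $c=j^2$ is totally negative. The symmetric elements are the $j\beta$ with $\beta$ pure, and $\Nrd(j\beta)=c\beta^2$.

We first find a positive definite form with reduced norm $a$ modulo squares. Diagonalize $h_v$ at the places where $D$ ramifies, and approximate the first $n-1$ entries there by positive symmetric elements $x_1,\dots,x_{n-1}$ of~$D$. Put $b=a/\prod\Nrd x_i$. At each ramified place, $b$ is the reduced norm of a symmetric element, so $bc$ is not a local square. Hence the field $K(\sqrt{bc})$ embeds in $D$, and there is a pure $\beta$ with $\beta^2=bc$. The element $j\beta$ has totally positive reduced norm $bc^2$, so it is definite at each real place. Some $K$-multiple $x_n$ of it is therefore positive. Let $h=\langle x_1,\dots,x_n\rangle$.

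Let $\Sigma$ be the finite set of finite places at which $h$ is not isometric to~$h_v$. At these places $D$ is split, and the two quadratic forms differ only in their Hasse invariants. We can write $h=h'\perp\langle x\rangle$ so that the binary quadratic form attached to $\langle x\rangle$ is anisotropic at every $v\in\Sigma$. For $n=1$ this is automatic, because a hyperbolic plane is determined by its discriminant. For $n>1$ it follows from weak approximation, because a local quadratic space of dimension at least $4$ contains an anisotropic plane.

The signed discriminant of this binary form is $\delta=c\Nrd x$. It is totally negative, and it is a nonsquare on $\Sigma$ and at any place $v_0$ where $D$ ramifies. So there is a $t\in K^*$ whose Hilbert symbol $(t,\delta)_v$ is $-1$ on $\Sigma$ and is $1$ outside $\Sigma\cup\{v_0\}$. This $t$ is totally positive, and $h'\perp\langle tx\rangle$ has the required localizations.
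\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tcoset}]
The condition is clearly necessary. Suppose that $[G]=\partial(h)+\partial(\mu)-\partial(\nu)$, where $h$ is a polarization of $X$ and $\mu$, $\nu$ are as in the definition of $R(\CC)$. By Lemma~\ref{Llocal} and (3), it is enough to find for each $i$ a positive definite form $h_i'$ of rank $n_i$ such that $h_i\perp\mu_i$ and $h_i'\perp\nu_i$ are isometric at all finite places.

In type~III take $h_i'=h_i$. In type~IV take any $h_i'$ of reduced norm $\Nrd h_i\Nrd\mu_i/\Nrd\nu_i$.

In types I and II we claim that a positive definite form $g$ of rank greater than $n_i$ represents every positive symmetric element~$x$. The form $g\perp\langle-x\rangle$ is isotropic at the real places. Its rank is at least $5$ in type~I and at least $4$ in type~II, so it is isotropic at the finite places. It is then isotropic globally, by the Hasse--Minkowski theorem and by its analog for quaternionic skew-hermitian forms of rank at least~$3$ \cite[\S10.4]{Scharlau}. This proves the claim. Now diagonalize $\nu_i$ and split its entries off from $h_i\perp\mu_i$ one at a time. What remains is the required form~$h_i'$.
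\end{proof}

\subsection{Proof of Theorem~\ref{Tpowers}}

The group $R(\CC)$ depends only on the simple factors of $\CC$, and the isogeny class of $X^n$ has invariant $nI_\CC$. By Lemma~\ref{Lwitt}, the order $d$ of $I_\CC$ divides~$4$. The first assertion of the theorem is therefore the case $G=0$ of Theorem~\ref{Tcoset}. The second follows from the next proposition.

\begin{proposition}\label{Pexample}
Let $E$ be the elliptic curve $y^2+y=x^3-x$ over $\BQ$, let $k'$ be the cubic field of discriminant $-31$, and let $A$ be the kernel of the trace map $\Res_{k'/\BQ}E\to E$. Then $A^n$ is isogenous to a principally polarized variety if and only if $4$ divides~$n$.
\end{proposition}

\begin{proof}
The condition is sufficient by Lemma~\ref{Lwitt}. For the converse, note that $A$ is the twist $E\otimes\Lambda$, where $\Lambda$ is the root lattice $A_2$ and $\Gamma_\BQ$ acts on it through~$S_3$. The curve $E$ has conductor $37$, and all its mod-$\ell$ representations are surjective \cite[5.5.6]{Serre}. Thus $\End^0A=\BQ$. For $\ell\ne31$ the field $\BQ(E[\ell])$ is unramified at $31$, so it is linearly disjoint from the Galois closure of~$k'$. Hence $A[\ell]$ is simple for $\ell\ne3,31$.

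The form on $\Lambda$ gives a polarization $\lambda$ with kernel $E[3]\otimes(\Lambda^\#/\Lambda)\cong E[3]$. Call this module~$M$. The class $\partial(3\lambda)$ is represented by $M'=E[3]\otimes(\Lambda/3\Lambda^\#)$, the twist of $M$ by the sign character. The modules $M$ and $M'$ are absolutely simple and not isomorphic.

Suppose $A^n$ has a polarization with trivial Witt class. Diagonalizing, we may take it to be $a_1\lambda\times\dots\times a_n\lambda$, with the $a_i$ squarefree positive integers. The $\ell$-part of its kernel, for $\ell\equiv2\bmod3$, is a sum of copies of the simple module $A[\ell]$. So each such prime divides an even number of the~$a_i$. Hence the prime-to-$3$ part $a$ of $\prod a_i$ is congruent to $1$ modulo~$3$.

The $3$-part of the Witt class is represented by $(M\otimes\phi)\perp(M'\otimes\phi')$, where $\phi$ and $\phi'$ are the diagonal forms over $\BF_3$ whose entries are the $a_i$ prime to $3$ and the remaining $a_i/3$, respectively. Both forms must be hyperbolic. So $n$ is even and $a\equiv(-1)^{n/2}\bmod3$. Therefore $4$ divides~$n$.
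\end{proof}

The variety $A^2$ has a polarization with kernel $M\times\widehat M$. This kernel has the same image as the trivial group scheme in the group $\mathcal B_2$ of \cite{Howe}, yet the isogeny class of $A^2$ contains no principally polarized variety. Thus no subset of $\mathcal B_2$ can describe the kernels in this class.

\subsection{Howe's construction revisited}

We conclude with the proof of Theorem~\ref{Tforced}. Let $k$, $p$ and $M$ be as in its statement.

\begin{lemma}\label{Lodd}
There is an abelian variety $A$ over $k$ such that $M$ has odd multiplicity as a composition factor of~$A[p]$.
\end{lemma}

\begin{proof}
Principally polarized varieties $B$ with an isometry $M\cong B[p]$ have a fine moduli space, which is a geometrically irreducible quasi-projective variety over~$k$. Choose a geometrically irreducible curve in it, and a simply branched map of degree $d\ge5$ from the smooth model of that curve to~$\mathbf P^1$. The geometric monodromy group is~$S_d$. By Hilbert's irreducibility theorem, there is a $B$ over an extension $k'/k$ of degree $d$ whose Galois closure has group $S_d$ and is linearly disjoint from~$k(M)$.

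Let $k''\supseteq k'$ be the fixed field of a subgroup $H\subseteq S_{d-1}$, and let $A=\Res_{k''/k}B$. Then $A[p]\cong M\otimes\BF_p[S_d/H]$. For a simple $\BF_p[S_d]$-module $U$, the module $M\otimes U$ is simple, and it is isomorphic to $M$ only when $U$ is trivial. So we need the trivial module to have odd multiplicity in $\BF_p[S_d/H]$.

If $p\nmid d$, take $H=S_{d-1}$, for which the multiplicity is~$1$. If $p\mid d$, take $H=S_{d-2}$. In terms of Specht modules, the class of the permutation module is then
\[
[S^{(d)}]+2[S^{(d-1,1)}]+[S^{(d-2,2)}]+[S^{(d-2,1,1)}].
\]
For an odd prime $p$ dividing $d\ge5$, the trivial module occurs in these four Specht modules with multiplicities $1$, $1$, $0$ and $0$ \cite[Theorems~24.1 and~24.15]{James}. The total is~$3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tforced}]
We apply Howe's twist to the variety $A$ of Lemma~\ref{Lodd}, and then argue with lattices in the spirit of \cite{SZ}. The Galois group of $k(A[p^\infty])/k$ is topologically finitely generated, so $k$ has a cyclic extension of degree $p$ not contained in this field. Let $\zeta$ now be a primitive $p$th root of unity, and let $X$ be the twist $A\otimes\BZ[\zeta]$ attached to this extension. Then $T_pX=T_pA\otimes\BZ_p[\zeta]$, the Galois action is $\BZ_p[\zeta]$-linear, and some element of $\Gamma_k$ that fixes $\mu_{p^\infty}$ acts as multiplication by~$\zeta$.

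Consider a polarization of a variety $Y$ isogenous to~$X$. We may assume that it is minimal, since descending a polarization replaces its kernel by a subquotient. Let $\psi$ be its alternating form on $T=T_pY\subset V_pX$. Both $T$ and $\psi$ are invariant under~$\zeta$. The module $T^\#/T$ is semisimple, so the central element $\zeta$ of order $p$ acts trivially on it. Thus
\[
\varpi T^\#\subseteq T\subseteq T^\#,\qquad\text{where }\varpi=\zeta-\zeta^{-1}.
\]
The adjoint of $\varpi$ is $-\varpi$. So $(x,y)\mapsto\psi(\varpi^{-1}x,y)\bmod\BZ_p(1)$ is a nondegenerate equivariant \emph{symmetric} pairing on $T/\varpi T^\#$, with values in~$\mu_p$.

The multiplicity of $M$ in a module with such a pairing is even. Indeed, $M$ is self-dual, so passing to $H^\perp/H$ for an isotropic $H$ preserves the parity, and we may assume that the module is anisotropic. Its $M$-isotypic part is then $M\otimes U$ for a vector space~$U$. The pairing there is the product of the alternating pairing on $M$ with a nondegenerate form on~$U$. That form must be alternating, so $\dim U$ is even.

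By the Brauer--Nesbitt theorem, $T^\#/\varpi T^\#$ has the same composition factors as $T_pX/\varpi T_pX\cong A[p]$, in which $M$ has odd multiplicity. Hence $M$ occurs in $T^\#/T$, which is the $p$-part of the kernel of the polarization.
\end{proof}

\end{document}
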